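\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pvol}{pvol}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Dehn fillings of the same volume]{Hyperbolic Dehn fillings of the same volume or pseudo complex volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em 2020 Mathematics Subject Classification}: 57K32, 11G50, 11J91, 14G22.}

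\begin{abstract}
Let $\M$ be a hyperbolic $3$-manifold with any number of cusps. We prove that the number of Dehn fillings of $\M$ sharing a volume, a complex volume or a pseudo complex volume is bounded in terms of $\M$. Consequently, the number of hyperbolic $3$-manifolds of volume $v$ is a locally bounded function of $v$, which answers a question of Gromov. We also extend to any number of cusps Jeon's classification of large fillings by pseudo complex volume, and his theorem that this invariant determines the complex volume.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
Hyperbolic $3$-manifolds in this paper are complete, orientable and of finite volume. Our starting point is the following \cite{thu,gro}.

\begin{theorem}[J\o rgensen, Thurston]
For every $v$, the number $N(v)$ of isometry classes of hyperbolic $3$-manifolds of volume $v$ is finite.
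\end{theorem}

The function $N$ is unbounded; see \cite{HM}. On a bounded interval, its behavior is governed by the Dehn fillings of finitely many manifolds. The next question goes back to Gromov \cite{gro}; see also \cite{jeon0,jeonI}.

\begin{question}\label{q}
\normalfont Is $N(v)$ locally bounded? For a given $n$-cusped hyperbolic $3$-manifold $\M$, is the number of Dehn fillings of $\M$ of volume $v$ bounded independently of $v$?
\end{question}

Jeon \cite{jeon3} answered the second part when $n=1$ and the cusp shape is quadratic. For the other $1$-cusped manifolds, Jeon and Oh \cite{JO} bounded the number of fillings with the volume of the $p/q$-filling by $O_\varepsilon((|p|+|q|)^\varepsilon)$. They also proved boundedness for the complex volume $\vol_\C=\vol+\ii\,\mathrm{CS}$ when $n=1$.

More is known for an approximation to the complex volume. Write $\M_\alpha$ for the filling along $\alpha=(\alpha_1,\dots,\alpha_n)$, where $\alpha_k$ is a slope $\pm(p_k,q_k)$, or is $\infty$ if the cusp is left unfilled. We say $\alpha$ is \emph{$R$-large} if $|\alpha_k|\geq R$ for all $k$. We say $\alpha$ is \emph{geodesic} if every cusp is filled, $\M_\alpha$ is hyperbolic, and the link formed by the cores is isotopic to a geodesic link. Every sufficiently large filling of all the cusps is geodesic. If $\lambda_k$ are the complex lengths of the cores, the \emph{pseudo complex volume} is
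\[
\pvol_\C\M_\alpha:=\vol_\C\M-\frac{\pi}{2}\sum_{k=1}^n\lambda_k \mod \ii\pi^2\Z .
\]
Let $N_\M(v)$, $N^\C_\M(v)$ and $N^{ps.\C}_\M(v)$ be the numbers of geodesic $\alpha$ whose volume, complex volume and pseudo complex volume, respectively, equal $v$.

\begin{theorem}[Jeon \cite{jeonI}]\label{jeon}
Suppose $n=2$. Then $N^{ps.\C}_\M$ is bounded. Moreover, if two sufficiently large fillings have the same pseudo complex volume, then their complex volumes agree, and their slopes are related, up to order, by matrices from a finite subset of $\mathrm{GL}_2(\Q)$.
\end{theorem}

The matrices are studied further in \cite{jeonI,jeonII}. For general $n$, large fillings are determined by their pseudo complex volume if the cusp shapes are non-quadratic and pairwise inequivalent under $\mathrm{GL}_2(\Q)$ \cite{jeon0}.

Our first result removes the restrictions on the number and the shapes of the cusps, and applies to the volume itself.

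\begin{theorem}\label{A}
Let $\M$ be an $n$-cusped hyperbolic $3$-manifold. There is a constant $c$, depending only on $\M$, such that
\[
N_\M(v)\leq c,\qquad N^\C_\M(v)\leq c,\qquad N^{ps.\C}_\M(v)\leq c
\]
for all $v$. In fact, at most $c$ geodesic fillings share any given total core length $\sum_k\re\lambda_k$.
\end{theorem}

The same proof settles the first part of Question \ref{q}.

\begin{theorem}\label{B}
For every $V>0$ there is $c(V)$ such that $N(v)\leq c(V)$ for all $v\leq V$.
\end{theorem}

Since Dehn filling decreases volume, Theorem \ref{B} also bounds the number of isometry classes of a given volume among all hyperbolic fillings of $\M$, geodesic or not.

Our last result extends the classification in Theorem \ref{jeon}. For the relation between the slopes, only the real part of the pseudo complex volume is needed.

\begin{theorem}\label{C}
Let $\M$ be an $n$-cusped hyperbolic $3$-manifold. There are $R>0$ and a finite set $S\subset\mathrm{GL}_2(\Q)$ such that the following hold for $R$-large fillings $\alpha,\alpha'$ of all the cusps.
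\begin{enumerate}
\item If $\M_\alpha$ and $\M_{\alpha'}$ have the same total core length, then $\vol\M_\alpha=\vol\M_{\alpha'}$. Moreover, every slope $\alpha'_j$ equals $\sigma(\alpha_k)$ for some $k$ and some $\sigma\in S$, and likewise with $\alpha$ and $\alpha'$ interchanged.
\item If $\pvol_\C\M_\alpha=\pvol_\C\M_{\alpha'}$, then $\vol_\C\M_\alpha=\vol_\C\M_{\alpha'}$.
\end{enumerate}
\end{theorem}

Part (2) proves, for large fillings, one implication of the conjecture in \cite[Section 1.1]{jeonI} that the two invariants are equivalent. We do not prove the converse. Nor do we describe how the slopes of two fillings of equal volume are related. Our constants are not effective.

\subsection{Key idea}
The volume is a real analytic function of the deformation parameter $u$, and the filling coefficients are meromorphic functions of $(u,\bar u)$. The fillings of size about $Q$ lie within $O(1/Q)$ of the complete structure, whereas the volume is analytic on a ball of fixed radius. Because of this disparity, the determinant method of Bombieri and Pila \cite{BP} loses only a bounded factor, instead of the usual $Q^\varepsilon$. A related phenomenon for integer points on subanalytic curves was found by Wilkie \cite{wilkie}, and point counting was brought to Question \ref{q} in \cite{jeon3,JO}. To handle slopes of very different sizes, we work over a non-archimedean field built from a sequence of counterexamples. There we use Noether normalization in the manner of Binyamini and Kato \cite{BK}.

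The outcome is an algebraic arc of filling coefficients along which the volume is constant. We show that no such arc exists, by combining Ax's theorem with the fact that the tangent spaces of the holonomy variety are positive Lagrangians.

For Theorem \ref{C} we follow Jeon in regarding a pair of fillings as an unlikely intersection of bounded height. We replace the case analysis of \cite{jeonI} by one symplectic argument, which shows that the pair lies in an isotropic subspace from a finite list.

\subsection{Outline of the paper}
Section \ref{back} contains background, and Section \ref{prel} contains the determinant lemma and the transcendence statement. In Section \ref{volsec} we bound the number of large fillings of a given volume. Section \ref{zp}, which is independent of Sections \ref{prel} and \ref{volsec}, treats the core holonomies. The main theorems are deduced in Section \ref{proofs}.

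\section{Background}\label{back}
Here $\M$ may be a finite disjoint union of cusped manifolds, with $n$ cusps in total. Its deformation space is then the product of those of the components.

\subsection{Holonomy variety}\label{hol}
Let $u_k,v_k$ be the logarithmic holonomies of a meridian and a longitude of the $k$-th cusp.

\begin{theorem}[Thurston, Neumann--Zagier \cite{thu,nz}]
Near the complete structure $u=0$, the deformations of $\M$ are parametrized by $u=(u_1,\dots,u_n)$. Their characters are even in each $u_k$. We have
\[
v_k=u_k\tau_k(u)=\tfrac12\,\partial\Phi/\partial u_k,
\]
where $\tau_k$ and $\Phi$ are holomorphic, $\im\tau_k(0)>0$, $\Phi(0)=0$, and $\Phi$ is even in each variable.
\end{theorem}

The matrix $H=(\partial v_k/\partial u_j)$ is symmetric, and $H(0)=\mathrm{diag}(\tau_k(0))$. We work on a small closed polydisc $U$ centered at $0$, on which $\im\tau_k>0$ and $\im H$ is positive definite. Put
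\[
x_k=(u_k,v_k),\qquad x=(x_1,\dots,x_n)=\xi+\ii\theta\quad(\xi,\theta\in\R^{2n}).
\]
Let $\omega$ denote the determinant form on a plane, and also the symplectic form $\sum_k\omega(a_k,b_k)$ on a sum of $n$ planes, over any field. The tangent space $T=\{\delta v=H\,\delta u\}$ is Lagrangian, and
\begin{equation}\label{pos}
\omega(\re y,\im y)=\overline{\delta u}^{\,t}(\im H)\,\delta u>0\qquad\text{for }0\neq y=(\delta u,\delta v)\in T.
\end{equation}
In particular, $\omega(y,\bar y)\neq0$ for such $y$, and \emph{$T$ meets the complexification of every real isotropic subspace trivially}. All this remains true when $\R$ is replaced by an ordered field.

Call a holomorphic germ at $0$ \emph{algebraic} if it is algebraic over $\Q(e^{u_1},\dots,e^{u_n})$. The $e^{v_k}$ are algebraic, since the holonomy variety is $n$-dimensional and defined over $\overline\Q$. So is the holonomy of an element that is loxodromic at $u=0$. Take finitely many nonvanishing algebraic germs, always including the $e^{v_k}$. Normalize the Zariski closure of their graph and pass to an open subset. This gives a smooth affine variety $\mathcal X$ over $\overline\Q$ and a point $o\in\mathcal X$ with the following properties: the germs are invertible regular functions on $\mathcal X$, the map $(e^{u_1},\dots,e^{u_n})$ is \'etale, and a neighborhood of $o$ is identified with a neighborhood of $U$ (after shrinking $U$). The entries of $H$ are regular on $\mathcal X$, and
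\begin{equation}\label{kahler}
\frac{d(e^{v_k})}{e^{v_k}}=\sum_jH_{kj}\frac{d(e^{u_j})}{e^{u_j}}
\end{equation}
is an identity of algebraic differentials.

Finally, put
\[
f=\tfrac14\Big(\Phi-\sum_ku_kv_k\Big),\qquad \Theta=\im f-\tfrac14\,\omega(\xi,\theta).
\]
Differentiating gives
\begin{equation}\label{schlafli}
df=-\tfrac14\,\omega(x,dx),\qquad d\Theta=-\tfrac12\,\omega(\xi,d\theta).
\end{equation}

\subsection{Dehn filling}
For $\alpha\in(\R^2\cup\{\infty\})^n$, put $e_k=(q_k,-p_k)$. The \emph{Dehn filling equations} are
\begin{equation}\label{fill}
\omega(e_k,x_k)=p_ku_k+q_kv_k=2\pi\ii\quad(\alpha_k\neq\infty),\qquad u_k=0\quad(\alpha_k=\infty).
\end{equation}
For $\alpha_k\neq\infty$ they say that $\omega(e_k,\theta_k)=2\pi$ and $\xi_k=\ell_ke_k$ for some real $\ell_k$. We set $\ell_k=0$ if $\alpha_k=\infty$. Then $2\pi\ell_k=\omega(\xi_k,\theta_k)=|u_k|^2\im\tau_k(u)$.

\begin{lemma}\label{est}
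There is $R>1$ such that, for every $R$-large $\alpha$, \eqref{fill} has a unique solution $u(\alpha)$ in $U$, and it lies in $\frac12U$. Write $\Theta(\alpha)=\Theta(u(\alpha))$. The following hold, with implied constants depending only on $\M$.
\begin{enumerate}
\item $|u_k(\alpha)|\asymp|\alpha_k|^{-1}$ and $\ell_k\asymp|\alpha_k|^{-2}$.
\item If $\alpha,\alpha'$ differ only in entries where both have norm at least $Q$, then $|u(\alpha)-u(\alpha')|=O(1/Q)$.
\item If $\alpha^I$ is obtained by replacing $\alpha_k$ with $\infty$ for all $k\notin I$, then $\Theta(\alpha^I)-\Theta(\alpha)\asymp\sum_{k\notin I}|\alpha_k|^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The equations read $u=G_\alpha(u)$, where $G_\alpha(u)_k=2\pi\ii/(p_k+q_k\tau_k(u))$, interpreted as $0$ if $\alpha_k=\infty$. On $U$ this component has size $\asymp|\alpha_k|^{-1}$, and its derivatives are $O(|\alpha_k|^{-1})$. So for $R$ large, $G_\alpha$ maps $U$ into $\frac12U$ with Lipschitz constant at most $\frac12$. This gives existence, uniqueness, (1) and (2).

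For (3), multiply the entries $\alpha_k$ with $k\notin I$ by $s\in[1,\infty)$. Since $\omega(e_k,\theta_k)$ is constant, \eqref{schlafli} gives
\[
\frac{d\Theta}{ds}=\frac12\sum_k\ell_k\,\omega\Big(\frac{de_k}{ds},\theta_k\Big)=\frac{\pi}{s}\sum_{k\notin I}\ell_k\asymp s^{-3}\sum_{k\notin I}|\alpha_k|^{-2}.
\]
Now integrate.
\end{proof}

\begin{theorem}[Thurston, Neumann--Zagier, Yoshida \cite{thu,nz,Y}]\label{nzy}
If $\alpha$ is a sufficiently large tuple of slopes or $\infty$, then $u(\alpha)$ gives the hyperbolic structure of $\M_\alpha$, and $\vol\M_\alpha=\vol\M+\Theta(\alpha)$. The $k$-th core has length $\ell_k$. Its holonomy $t_k=e^{\lambda_k}$ satisfies $(e^{u_k},e^{v_k})=(t_k^{q_k},t_k^{-p_k})$. If all cusps are filled, then
\[
\vol_\C\M_\alpha\equiv\pvol_\C\M_\alpha-\ii f(u(\alpha))\mod\ii\pi^2\Z.
\]
\end{theorem}

\subsection{Anomalous subvarieties}
We use the following form of Ax's theorem \cite[Theorem 3]{ax}.

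\begin{theorem}[Ax]\label{ax}
Let $K$ be a field of characteristic $0$. Let $a_1,\dots,a_m\in K((z))$, $m\geq1$, be $\Q$-linearly independent modulo $K$, and let $b_j\neq0$ satisfy $\dot b_j=\dot a_jb_j$. Then $K(a_1,\dots,a_m,b_1,\dots,b_m)$ has transcendence degree at least $m+1$ over $K$.
\end{theorem}

Let $\G^N$ be the $N$-dimensional multiplicative torus and $\mathcal Z\subset\G^N$ an irreducible variety over $\overline\Q$. An irreducible $\mathcal Y\subset\mathcal Z$ of positive dimension is \emph{$b$-anomalous} $(b\geq1)$ if it lies in a coset of dimension $N-b-\dim\mathcal Z+\dim\mathcal Y$. It is \emph{torsion anomalous} if it lies in a torsion coset of dimension less than $N-\dim\mathcal Z+\dim\mathcal Y$. The next statements are \cite[Lemma 8.1]{BMZ0} and \cite[Lemma 5]{BMZ1}; see also \cite[Section 2]{jeonI}.

\begin{theorem}[Bombieri--Masser--Zannier]\label{bmz}
\leavevmode
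\begin{enumerate}
\item For each height bound, only finitely many points of $\mathcal Z$ within that bound lie in an algebraic subgroup of dimension less than $N-\dim\mathcal Z$ but in no torsion anomalous subvariety.
\item There is a finite set of subtori such that every maximal $b$-anomalous $\mathcal Y\subset\mathcal Z$ lies in a coset of one of them having dimension $N-b-\dim\mathcal Z+\dim\mathcal Y$.
\end{enumerate}
\end{theorem}

\section{Preliminary results}\label{prel}
\subsection{A determinant lemma}
Let $K$ be complete for a nontrivial non-archimedean absolute value $\|\cdot\|$. Let $\mathcal T=K\langle w_1,\dots,w_N\rangle$ be the Tate algebra of power series converging on the closed unit polydisc. We recall some facts from \cite[Section 2.2]{bosch}. The ring $\mathcal T$ is noetherian. If $\mathfrak p$ is prime and $\mathcal A=\mathcal T/\mathfrak p$ has dimension $m$, there is a homomorphism $K\langle y_1,\dots,y_m\rangle\to\mathcal T$, not increasing Gauss norms, which makes $\mathcal A$ a finite extension of $K\langle y\rangle$. By going-down, every maximal ideal of $\mathcal A$ has height $m$.

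\begin{lemma}\label{det}
Let $\Gamma\subset K$ be a subring with $\|\gamma\|\geq1$ for all nonzero $\gamma\in\Gamma$. Let $r<1$, and let $\Sigma\subset\{w\in K^N:\|w_j\|\leq r\}$ be an infinite set whose ideal $\mathfrak p\subset\mathcal T$ is prime. Put $\mathcal A=\mathcal T/\mathfrak p$ and $m=\dim\mathcal A$. Suppose $g_0,\dots,g_s\in\mathcal A$ satisfy $\inf_\Sigma\|g_0\|>0$, and each $g_l/g_0$ maps $\Sigma$ into $\Gamma$. Then $K(g_1/g_0,\dots,g_s/g_0)$ has transcendence degree at most $m$ over $K$.
\end{lemma}
\begin{proof}
We have $m\geq1$ because $\Sigma$ is infinite, and we may assume $s=m+1$. Take $y_1,\dots,y_m$ as above. After subtracting their constant terms, we have $\|y_j\|\leq r$ on $\Sigma$. Let $b_1=1,b_2,\dots,b_J$ generate $\mathcal A$ over $K\langle y\rangle$, and express each $g_lb_j$ in terms of these generators. By induction on $D$, every monomial $G$ of degree $D$ in $g_0,\dots,g_{m+1}$ has an expansion
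\[
G=\sum_{j\leq J,\ \nu\in\Z_{\geq0}^m}c_{G,j,\nu}\,b_jy^\nu,\qquad\|c_{G,j,\nu}\|\leq C^D.
\]
Here and below, the positive constants $C,c$ are independent of $D$.

There are $\mu=\binom{D+m+1}{m+1}$ such monomials. Let $\Delta$ be the determinant of their values at any $\mu$ points of $\Sigma$. Expand $\Delta$ by multilinearity. A term vanishes unless its $\mu$ pairs $(j,\nu)$ are distinct. In that case, for $D$ large, at least half of them have $|\nu|\geq c\mu^{1/m}$. Hence
\[
\|\Delta\|\leq\big(C^Dr^{c\mu^{1/m}}\big)^\mu
\]
after adjusting the constants.

On the other hand, $\Delta$ is an element of $\Gamma$ times the product of the values of $g_0^D$ at the chosen points. So $\Delta=0$ or $\|\Delta\|\geq c^{D\mu}$. Since $\mu^{1/m}$ grows like $D^{1+1/m}$, for $D$ large all these determinants vanish. Thus the monomials are linearly dependent on $\Sigma$, hence in $\mathcal A$.
\end{proof}

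\subsection{Algebraic arcs of constant volume}
Let $K_0\supset\R$ be an ordered field and $K=K_0(\ii)$. Order $\F=K_0((z))$ by making $z$ positive and infinitesimal. A dot denotes $d/dz$, and a bar denotes conjugation of $K((z))$ over $\F$.

An \emph{arc} is a $\C$-algebra homomorphism $\varphi$, from the functions holomorphic near $U$ to $K[[z]]$, such that
\[
\frac{d}{dz}\varphi(g)=\sum_j\varphi(\partial g/\partial u_j)\frac{d}{dz}\varphi(u_j)
\]
for all $g$, and $\im\varphi(H)$ is positive definite over $\F$. We write $x=\xi+\ii\theta$, $e^x$ and $H$ for the images under $\varphi$, and $e^{\bar x}$ for the conjugate of $e^x$. The subspace $T\subset K((z))^{2n}$ is defined by this $H$. It satisfies \eqref{pos} and contains $\dot x$.

\begin{proposition}\label{arc}
Given an arc, suppose there are nonzero $e_k\in\F^2$, with entries algebraic over $K(z)$, such that
\begin{equation}\label{hyp}
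\omega(e_k,\xi_k)=0,\qquad\omega(e_k,\theta_k)\in K_0\qquad(1\leq k\leq n).
\end{equation}
If $\omega(\xi,\dot\theta)=0$, then $\dot x=0$.
\end{proposition}
\begin{proof}
Suppose $\dot x\neq0$. We first set up the linear algebra over $\F$. Let $L=\bigoplus_k\F e_k$, a Lagrangian in $\F^{2n}$. By \eqref{pos}, $T=\{\eta+\ii J\eta:\eta\in\F^{2n}\}$ for a linear map $J$ with $J^2=-1$ and $\omega(\eta,J\eta)>0$ for $\eta\neq0$. Let $W_+$ and $W_-$ be the smallest subspaces of $\F^{2n}$ defined over $\Q$ that contain $\dot\xi$ and $\dot\theta$ respectively. Put
\[
A_\pm=W_\pm\cap L,\qquad P=\{\eta\in W_+:J\eta\in W_-\}.
\]
The map
\begin{equation}\label{inj}
A_+\times A_-\times P\longrightarrow W_+\times W_-,\qquad(a,b,\eta)\longmapsto(a+\eta,\,b+J\eta)
\end{equation}
is injective. Indeed, if both $\eta$ and $J\eta$ lie in $L$, then $\omega(\eta,J\eta)=0$, so $\eta=0$.

Let $E$ be the field generated over $K(z)$ by the entries of $e_k,x,\bar x,e^x,e^{\bar x}$. Let $\mathcal D$ be the $K((z))$-vector space of $K(z)$-derivations $E\to K((z))$. The entries of $x,\bar x$ have the same $\Q$-span as those of $\xi$ and $\ii\theta$. Modulo $K$, this span has dimension $\dim W_++\dim W_-$. By Theorem \ref{ax},
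\begin{equation}\label{lower}
\dim\mathcal D=\operatorname{tr.deg}_{K(z)}E\geq\dim W_++\dim W_-.
\end{equation}

Let $D\in\mathcal D$; in this paragraph, subspaces are tensored with $K((z))$. Since $D$ kills $e_k$ and $\dot e_k$, \eqref{hyp} gives $D\xi\in A_+$ and $D\theta\in A_-$. Put $y=De^x/e^x$ and $y^*=De^{\bar x}/e^{\bar x}$, entrywise. Extending $D$ to $K((z))$ and applying \eqref{kahler} and its conjugate, we get $y\in T$ and $y^*\in\overline T$. Hence $\eta=(y+y^*)/2$ satisfies $J\eta=(y-y^*)/(2\ii)$. If an integral combination of the entries of $\xi$ is constant, then so is the corresponding monomial in $e^xe^{\bar x}$. Thus $\eta\in W_+$. In the same way, using $e^x/e^{\bar x}$, we get $J\eta\in W_-$. So $D\mapsto(D\xi,D\theta,\eta)$ maps $\mathcal D$ into $A_+\times A_-\times P$, and it is injective by the definition of $E$. By \eqref{lower}, \emph{this map and \eqref{inj} are both bijective}.

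Write $\xi_k=\ell_ke_k$. Differentiating \eqref{hyp} gives
\begin{equation}\label{swap}
\omega(e_k,\dot\theta_k)=-\omega(\dot e_k,\theta_k),
\end{equation}
so the assumption $\omega(\xi,\dot\theta)=0$ becomes $\sum_k\ell_k\,\omega(\dot e_k,\theta_k)=0$. This is a relation in $E$. Given $a=(a_ke_k)_k\in A_+$, apply to it a derivation with $D\xi=a$ and $D\theta=0$. We get $\sum_ka_k\,\omega(\dot e_k,\theta_k)=0$. That is,
\[
\omega(a,\dot\theta)=0\qquad\text{for all }a\in A_+.
\]

Since \eqref{inj} is onto, we can write $(0,\dot\theta)=(a+\eta,b+J\eta)$. Then $\eta=-a\in A_+$, so $0=\omega(\eta,\dot\theta)=\omega(\eta,J\eta)$. Therefore $\eta=0$ and $\dot\theta=b\in A_-$. In particular $\omega(e_k,\dot\theta_k)=0$ for every $k$, and \eqref{swap} gives $\omega(\dot e_k,\theta_k)=0$. Apply to the last relation a derivation with $D\theta=\dot\theta$. We get $\omega(\dot e_k,\dot\theta_k)=0$. Consequently
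\[
\omega(\dot\xi,\dot\theta)=\sum_k\big(\dot\ell_k\,\omega(e_k,\dot\theta_k)+\ell_k\,\omega(\dot e_k,\dot\theta_k)\big)=0,
\]
which contradicts \eqref{pos}.
\end{proof}

\section{Large fillings of the same volume}\label{volsec}
\begin{theorem}\label{count}
Let $R$ be as in Lemma \ref{est}. There is $c$ such that, for every $v$, at most $c$ of the $R$-large $\alpha\in(\Z^2\cup\{\infty\})^n$ satisfy $\Theta(\alpha)=v$.
\end{theorem}

Suppose the theorem is false. We construct an arc that contradicts Proposition \ref{arc}.

\subsection{Choice of a scale}
There are finite sets $S_i$ of $R$-large integral tuples such that $\#S_i\to\infty$ and $\Theta$ is constant on each $S_i$. Choose a maximal $I\subset\{1,\dots,n\}$ for which there is such a sequence with all elements of each $S_i$ agreeing in the entries indexed by $I$. Fix such a sequence, with $\#S_i\geq2$. By maximality:
\begin{equation}\label{mult}
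\text{for $k\notin I$, the fibers of $\alpha\mapsto\alpha_k$ on $S_i$ have size bounded independently of $i$.}
\end{equation}
Let $Q_i$ be the minimum of $|\alpha_k|$ over $\alpha\in S_i$ and $k\notin I$. The number $\Theta(\alpha^I)-\Theta(\alpha)$ is the same for all $\alpha\in S_i$. So Lemma \ref{est}(3) gives
\begin{equation}\label{scale}
\min_{k\notin I}|\alpha_k|\asymp Q_i\qquad(\alpha\in S_i).
\end{equation}
By \eqref{mult} and \eqref{scale}, $Q_i\to\infty$. By Lemma \ref{est}(2), the set $u(S_i)$ has diameter $O(1/Q_i)$.

For each $k$ in turn, consider the median of $\log|\alpha_k|/\log Q_i\in[0,\infty]$ over $S_i$. Along a subsequence it is bounded or tends to $\infty$. Keep the lower half of $S_i$ in the first case and the upper half in the second, without changing $Q_i$. We obtain $\Lambda\subset\{1,\dots,n\}$ and $C$ such that, uniformly for $\alpha\in S_i$,
\begin{equation}\label{split}
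|\alpha_k|\leq Q_i^C\quad(k\in\Lambda),\qquad\frac{\log|\alpha_k|}{\log Q_i}\to\infty\quad(k\notin\Lambda).
\end{equation}
By \eqref{scale}, there is $k_0\in\Lambda\setminus I$. By \eqref{mult}, the number of values of $\alpha_{k_0}$ on $S_i$ tends to infinity.

\subsection{A non-archimedean limit}
Fix a non-principal ultrafilter on the indices $i$. Take the ring of complex sequences $(a_i)$ such that, for some $d$, $|a_i|\leq Q_i^d$ for almost all $i$. Divide it by the ideal of sequences such that, for every $d$, $|a_i|\leq Q_i^{-d}$ for almost all $i$. The quotient $K$ is Robinson's field of asymptotic numbers \cite{LR}. It is complete for the non-archimedean absolute value
\[
\|[a_i]\|=\exp\lim\frac{\log|a_i|}{\log Q_i}.
\]
We have $K=K_0(\ii)$, where $K_0\supset\R$ is the ordered field of classes of real sequences. The classes of integer sequences form a subring $\Gamma$, whose nonzero elements have absolute value at least $1$.

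Introduce variables $u^*$, and for holomorphic $g(u)$ put $g^*(u^*)=\overline{g(\overline{u^*})}$. Replacing $\bar g$ by $g^*$ extends $\xi,\theta,\Theta$ holomorphically to $U\times U$, and \eqref{schlafli} persists.

Choose $a_i\in u(S_i)$. For $g$ holomorphic near $U\times U$, expand
\[
g\big(a_i+Q_i^{-1/2}w,\ \bar a_i+Q_i^{-1/2}w^*\big)
\]
in powers of $w,w^*$, and take the class of each coefficient in $K$. By Cauchy's estimates, the coefficients of degree $d$ have absolute value at most $e^{-d/2}$. This defines a homomorphism $g\mapsto\hat g$ to $\mathcal T=K\langle w,w^*\rangle$, compatible with the chain rule.

A sequence $\alpha^{(i)}\in S_i$ defines a point $(w,\bar w)\in K^{2n}$ by $w=[Q_i^{1/2}(u(\alpha^{(i)})-a_i)]$. Its coordinates have absolute value at most $e^{-1/2}$. By Taylor's theorem with remainder,
\begin{equation}\label{eval}
\hat g(w,\bar w)=\Big[g\Big(u(\alpha^{(i)}),\overline{u(\alpha^{(i)})}\Big)\Big].
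\end{equation}
From now on we omit the hats. For $k\in\Lambda$ define
\begin{equation}\label{pq}
\delta_k=u_kv_k^*-u_k^*v_k,\qquad p_k=\frac{2\pi\ii\,(v_k+v_k^*)}{\delta_k},\qquad q_k=-\frac{2\pi\ii\,(u_k+u_k^*)}{\delta_k}.
\end{equation}
These satisfy
\begin{equation}\label{two}
p_ku_k+q_kv_k=2\pi\ii,\qquad p_ku^*_k+q_kv^*_k=-2\pi\ii.
\end{equation}
At a filling point, $\delta_k=-4\pi\ii\,\ell_k$. By Lemma \ref{est}(1) and \eqref{split}, we therefore have $\|\delta_k\|\geq e^{-2C}$ at each of our points. The value of $(p_k,q_k)$ there is $[\alpha_k^{(i)}]\in\Gamma^2$.

Choose infinitely many sequences with distinct classes $[\alpha^{(i)}_{k_0}]$, and let $\Sigma$ be the resulting set of points. The ideal of $\Sigma$ in $\mathcal T$ is a finite intersection of primes. Passing to an infinite subset, we may assume it is a prime $\mathfrak p$. Put $\mathcal A=\mathcal T/\mathfrak p$ and $m=\dim\mathcal A$. By \eqref{eval}, \eqref{split} and Lemma \ref{est}(1),
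\begin{equation}\label{inA}
\Theta\in K,\qquad x_k=x_k^*=0\quad(k\notin\Lambda)\qquad\text{in }\mathcal A.
\end{equation}

\subsection{Proof of Theorem \ref{count}}
Let $\mathcal Z$ be the Zariski closure of the image of $\Sigma$ under $(p_k,q_k)_{k\in\Lambda}$. Its coordinate ring is the subalgebra of $\operatorname{Frac}\mathcal A$ generated by the $p_k,q_k$, so $\mathcal Z$ is irreducible. It is defined over $K_0$ and has infinitely many points. Lemma \ref{det}, with $g_0=\prod_{k\in\Lambda}\delta_k$, gives
\[
1\leq\dim\mathcal Z\leq m.
\]
Choose a point of $\Sigma$ whose image is smooth on $\mathcal Z$. We claim that the induced map of completed local rings $\widehat{\mathcal O}_{\mathcal Z}\to\widehat{\mathcal A}$ is an isomorphism.

By \eqref{eval}, $\im H$ is positive definite over $K_0$ at this point. Consider a Zariski tangent vector of $\mathcal A$ that is killed by all $p_k,q_k$. It gives $\delta x\in T$, and by \eqref{two} and \eqref{inA},
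\[
p_k\,\delta u_k+q_k\,\delta v_k=0\quad(k\in\Lambda),\qquad\delta x_k=0\quad(k\notin\Lambda).
\]
Thus $\delta x$ lies in the complexification of a real isotropic subspace, and $\delta x=0$ by \eqref{pos}. Likewise $\delta x^*=0$. So the map of completed local rings is onto. Its source is a domain of dimension at most $m$, and its target has dimension $m$. The claim follows.

Choose $\dim\mathcal Z$ of the coordinates that give local parameters on $\mathcal Z$ at our point. Add $z$ to one of them and keep the others fixed. This gives a nonconstant formal curve $(p_k(z),q_k(z))_{k\in\Lambda}$ in $\mathcal Z$, whose entries lie in $K_0[[z]]$ and are algebraic over $K(z)$. By the claim, it lifts to a homomorphism $\varphi:\mathcal A\to K[[z]]$. Concretely, $\varphi$ substitutes series $u(z),u^*(z)$ into Taylor expansions at the chosen point.

Both $u(z)$ and $\overline{u^*(z)}$ solve the equations
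\[
p_k(z)u_k+q_k(z)v_k=2\pi\ii\quad(k\in\Lambda),\qquad u_k=0\quad(k\notin\Lambda),
\]
and they have the same constant term. We have just seen that the linearized system is nonsingular, so $u^*(z)=\overline{u(z)}$. Hence $\varphi(g^*)=\overline{\varphi(g)}$ for holomorphic $g(u)$. The matrix $\im\varphi(H)$ is positive definite because its constant term is. Thus $\varphi$ defines an arc.

Put $e_k=(q_k(z),-p_k(z))$ for $k\in\Lambda$, and $e_k=(1,0)$ otherwise. Then \eqref{hyp} holds by \eqref{two} and \eqref{inA}. Since $\varphi(\Theta)$ is constant, \eqref{schlafli} gives $\omega(\xi,\dot\theta)=0$. Proposition \ref{arc} now says that $x(z)$ is constant. By \eqref{pq}, so are all $p_k(z),q_k(z)$. This is a contradiction.\qed

\section{A weak version of the Zilber--Pink conjecture}\label{zp}
A sequence in an irreducible variety is \emph{generic} if every proper subvariety contains only finitely many of its terms. We identify all tangent spaces of $\G^N$ with $\C^N$ by translation, and write $h$ for the Weil height.

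\subsection{Points of bounded height}
The first lemma is the form of Jeon's height bound \cite{jeon2} that we need. Its proof is Habegger's method \cite{hab}, and we include it for completeness.

\begin{lemma}\label{height}
Let $(P_i)$ be a generic sequence of algebraic points in an irreducible $\mathcal Z\subset\G^N$ over $\overline\Q$. Let $\phi_i$ be rational matrices, converging to a real matrix $\phi$, such that $\phi_i$ kills $P_i$ in $(\overline\Q^*\otimes\Q)^N$. If $\phi$ is injective on the tangent space at some smooth point of $\mathcal Z$, then $h(P_i)$ is bounded.
\end{lemma}
\begin{proof}
We may assume $d=\dim\mathcal Z\geq1$. Keep $d$ rows so that $\phi$ is an isomorphism on that tangent space. Let $\psi$ be a rational matrix near $\phi$, and let $q$ be a large integer with $q\psi$ integral. The constants $c,c',C$ below are independent of $\psi$ and $q$.

The map $\psi\circ\log$ sends a fixed neighborhood of the smooth point injectively onto a set containing a ball of fixed radius. Counting translates by $2\pi\ii\,\Z^d$ shows that $q\psi:\mathcal Z\to\G^d$ has degree at least $cq^d$. On the closure of its graph in $\mathbb P^N\times\mathbb P^d$, let $D_1,D_2$ be the two hyperplane classes. Then $D_2^d\geq cq^d$. Also $D_2^{d-1}D_1\leq Cq^{d-1}$, since the map is given by forms of degree $O(q)$. By Siu's criterion \cite[Theorem 2.2.15]{laz}, $D_2-c'qD_1$ is big. Hence $h(q\psi(P))\geq c'q\,h(P)-O_{\psi,q}(1)$ on a dense open subset of $\mathcal Z$.

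On the other hand, $h(q\psi(P_i))\leq Cq\,|\psi-\phi_i|\,h(P_i)$. The lemma follows by choosing $\psi$ with $C|\psi-\phi|<c'/2$.
\end{proof}

The next lemma follows from Theorem \ref{bmz} by a standard projection argument; compare \cite{HP}. We write $\langle\cdot\rangle$ for the smallest torsion coset containing a set.

\begin{lemma}\label{bhzp}
If $(P_i)$ is a generic sequence of bounded height in an irreducible $\mathcal Z\subset\G^N$ over $\overline\Q$, then $\dim\langle P_i\rangle+\dim\mathcal Z\geq\dim\langle\mathcal Z\rangle$ for all large $i$.
\end{lemma}
\begin{proof}
We may assume $\langle\mathcal Z\rangle=\G^N$. We use induction on $\dim\mathcal Z$, the case of a point being trivial.

Suppose the inequality fails along a subsequence. By Theorem \ref{bmz}(1), we may assume each $P_i$ lies in a subvariety $\mathcal Y_i\subset\mathcal Z$ of positive dimension with $\dim\langle\mathcal Y_i\rangle<N-\dim\mathcal Z+\dim\mathcal Y_i$. Let $G_i$ be the smallest subtorus having a coset that contains $\mathcal Y_i$. Write $\dim G_i=N-b_i-\dim\mathcal Z+\dim\mathcal Y_i$, so that $b_i\geq1$.

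Enlarge $\mathcal Y_i$ to a maximal $b_i$-anomalous subvariety $\mathcal Y_i'$. By Theorem \ref{bmz}(2), along a further subsequence $\mathcal Y'_i$ lies in a coset of a fixed subtorus $G$, where $G\supset G_i$ and $\dim G-\dim G_i=\dim\mathcal Y_i'-\dim\mathcal Y_i$. Therefore the torsion coset $\langle\mathcal Y_i\rangle G$ has codimension greater than $\dim\mathcal Z-\dim\mathcal Y_i'$.

Let $\mathcal Z'$ be the closure of the image of $\mathcal Z$ in $\G^N/G$. The variety $\mathcal Y'_i$ lies in the fiber through $P_i$. By genericity, $\dim\mathcal Y_i'\leq\dim\mathcal Z-\dim\mathcal Z'$ for large $i$. So $\dim\mathcal Z'<\dim\mathcal Z$, and the image of $P_i$ lies in a torsion coset of codimension greater than $\dim\mathcal Z'$. These images form a generic sequence of bounded height, and $\langle\mathcal Z'\rangle=\G^N/G$. This contradicts the induction hypothesis.
\end{proof}

\subsection{Isotropic subspaces}
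Let $\M=\M_1\sqcup\M_2$, where each $\M_j$ is a finite union of cusped manifolds. Put $\epsilon_k=1$ for the cusps of $\M_1$ and $\epsilon_k=-1$ for those of $\M_2$. Let $f_1,f_2$ be the functions $f$ of $\M_1,\M_2$, and set $\Omega(a,b)=\sum_k\epsilon_k\,\omega(a_k,b_k)$.

\begin{theorem}\label{iso}
Let $g$ be an algebraic germ with $g(0)\neq0$ and $dg(0)=0$. There are $R$ and a finite set $S\subset\mathrm{GL}_2(\Q)$ with the following property. If $\alpha$ is an $R$-large filling of all the cusps of $\M$ and $g(u(\alpha))\prod_kt_k^{\epsilon_k}$ is a root of unity, then
\begin{enumerate}
\item $f_1=f_2$ at $u(\alpha)$;
\item for every $j$ there are $k$ with $\epsilon_k=-\epsilon_j$ and $\sigma\in S$ such that $\alpha_j=\sigma(\alpha_k)$ as slopes.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose not, and enumerate $\mathrm{GL}_2(\Q)$. For each $i$ there is an $i$-large $\alpha^{(i)}$ that satisfies the hypothesis but violates the conclusion when $S$ consists of the first $i$ matrices. We pass to subsequences freely. Let $x^{(i)}\to0$ be the filling points and $T_i$ the tangent spaces there. Put $L_i=\bigoplus_k\C e_k^{(i)}$. Both $T_i$ and $L_i$ are isotropic for $\omega$ and for $\Omega$, and $\C^{2n}=L_i\oplus T_i$. For each $k$, a given line equals $\C e_k^{(i)}$ for only finitely many $i$.

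\emph{Step 1: a splitting.} Take $\mathcal X$ as in Section \ref{hol}, with $g$ among the germs. The filling points are isolated solutions of the equations $e^{p_ku_k+q_kv_k}=1$ on $\mathcal X$, so they are algebraic. We may assume they are generic in an irreducible $\mathcal Y\subset\mathcal X$, which then contains $o$.

Let $P_i$ be their images under the unramified map $(e^x,g):\mathcal X\to\G^{2n+1}$, and let $\mathcal Z$ be the closure of the image of $\mathcal Y$. For large $i$, $P_i$ is smooth on $\mathcal Z$. The tangent space $\tilde B_i\subset\C^{2n}\oplus\C$ at $P_i$ is the graph of $d\log g$ over a subspace $B_i\subset T_i$.

Apply Lemma \ref{height} to the linear forms $\omega(e_k^{(i)},x_k)$, each divided by its largest coefficient. A limit of these forms has kernel $L_\infty\oplus\C$, where $L_\infty$ is the complexification of a real Lagrangian. By \eqref{pos}, this limit is injective on $\tilde B_i$. So $h(P_i)$ is bounded.

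Let $\tilde A_i$ and $\tilde W$ be the tangent spaces of $\langle P_i\rangle$ and $\langle\mathcal Z\rangle$. Theorem \ref{nzy} and the hypothesis give
\begin{equation}\label{Atilde}
\tilde A_i\subset\Big\{\big((a_ke_k^{(i)})_k,\ \gamma\big):\gamma+\sum_k\epsilon_ka_k=0\Big\}.
\end{equation}
Thus $\tilde A_i\cap\tilde B_i=0$, and Lemma \ref{bhzp} yields $\tilde W=\tilde A_i\oplus\tilde B_i$. Since $L_i\cap T_i=0$, it also follows from \eqref{Atilde} that $(0,1)\notin\tilde W$. So $\tilde W$ is the graph of a rational linear form $\chi$ on a rational subspace $W\subset\C^{2n}$, and
\begin{equation}\label{AB}
W=A_i\oplus B_i,\qquad A_i\subset L_i,\quad B_i\subset T_i.
\end{equation}

The smallest torsion coset containing $e^x(\mathcal Y)$ contains the identity, because $o\in\mathcal Y$. So it is the subtorus $\exp W$. Hence $x\in W$ on $\mathcal Y$ near $o$. By genericity, no proper rational subspace of $W$ contains infinitely many $x^{(i)}$.

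\emph{Step 2: $\omega|_W$ is nondegenerate and $\chi=0$.} Both summands in \eqref{AB} are isotropic. So the radical of $\omega|_W$ is the sum of its intersections with $A_i$ and $B_i$, and the same is true for $\Omega|_W$. If $b\in B_i$ is in the radical of $\omega|_W$, then $\omega(b,\bar b)=0$, so $b=0$. Thus this radical lies in $L_i$ for all large $i$, and therefore it is zero. In particular, $A_i$ and $B_i$ are Lagrangian in $(W,\omega)$.

Let $B_\infty$ be a limit of the $B_i$. It lies in the tangent space at $0$, so $W=B_\infty\oplus\overline{B_\infty}$ by \eqref{pos}. We have $\chi=d\log g$ on $B_i$, and $dg(0)=0$. Hence $\chi$ vanishes on $B_\infty$. Being rational, it vanishes on $W$. Now \eqref{Atilde} and \eqref{fill} give
\begin{equation}\label{orth}
\Omega(a,x^{(i)})=2\pi\ii\sum_k\epsilon_ka_k=0\qquad\text{for all }a=(a_ke_k^{(i)})_k\in A_i.
\end{equation}

\emph{Step 3: $\Omega|_W=0$.} Let $W_0$ be the radical of $\Omega|_W$, a rational subspace. Write $x^{(i)}=a+b$ according to \eqref{AB}. By \eqref{orth}, $b$ is $\Omega$-orthogonal to $A_i$ as well as to $B_i$. So $b\in W_0$, and the image $y_i$ of $x^{(i)}$ in $W/W_0$ lies in the image of $A_i$.

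The projections onto $L_i$ along $T_i$ are uniformly bounded, because the real Lagrangians form a compact set and all are transverse to $\lim T_i$. These projections preserve $W$ and $W_0$. They therefore induce uniformly bounded projections $\rho_i$ of $W/W_0$, which fix $y_i$ and kill the image of $B_i$.

Consider the Zariski closure of the image of $\mathcal Y$ in $\exp W/\exp W_0$. Its logarithm is an analytic germ at $0\in W/W_0$. By genericity, for large $i$ the point $y_i$ is smooth on this germ, with tangent space the image of $B_i$. We now use Whitney's lemma \cite[Theorem 22.1]{whit}: if nonzero smooth points of an analytic set tend to $0$, then the angle between each point and the tangent space there tends to $0$. If $y_i\neq0$ infinitely often, it follows that $y_i/|y_i|=\rho_i(y_i/|y_i|)\to0$, which is absurd. So $x^{(i)}\in W_0$ for large $i$. By Step 1, $W_0=W$.

\emph{Step 4: conclusion.} By \eqref{schlafli}, $d(f_1-f_2)=-\frac14\Omega(x,dx)$. By Step 3, this form vanishes on the smooth locus of $\mathcal Y$ near $o$. So $f_1-f_2$ is constant on each local component of $\mathcal Y$ at $o$, and it is zero at $o$. Hence (1) holds for large $i$.

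Let $\Pi$ be the $\omega$-orthogonal projection onto $W$, a rational matrix independent of $i$. For $l\in L_i$, the vector $\Pi l\in W$ is $\omega$-orthogonal to $A_i$, so it lies in $A_i$. Thus the $2\times2$ block $\Pi_{kj}$ maps $\C e_j^{(i)}$ into $\C e_k^{(i)}$. If it had rank one, then for every large $i$ either the first line would be its kernel or the second would be its image. This is impossible, so each block is zero or invertible.

Fix $j$, and suppose $\Pi_{kj}=0$ whenever $\epsilon_k=-\epsilon_j$. For $a$ in the $j$-th plane, we then have $\omega(\Pi a,\cdot)=\epsilon_j\Omega(\Pi a,\cdot)$, which vanishes on $W$. By Step 2, $\Pi a=0$. So the $j$-th plane is $\omega$-orthogonal to $W$, and $x_j^{(i)}=0$. This contradicts \eqref{fill}. Hence some $\Pi_{kj}$ with $\epsilon_k=-\epsilon_j$ is invertible, and $e_j^{(i)}$ is proportional to $\Pi_{kj}^{-1}e_k^{(i)}$.

So (2) holds for large $i$ with a fixed finite set of matrices. This contradicts the choice of $\alpha^{(i)}$.
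\end{proof}

\section{Proofs of Theorems \ref{A}--\ref{C}}\label{proofs}
The mirror image $\overline\M$ has a meridian--longitude basis in which the filling $(-p_k,q_k)_k$ has filling point $(\bar u_k,-\bar v_k)_k$. Its core holonomies are $\bar t_k$, and its value of $f$ is $-\bar f$. So a filling $\alpha$ of $\M$ gives a \emph{doubled filling} of $\M\sqcup\overline\M$. For the doubled filling, the product of the core holonomies is $\exp(2\sum_k\ell_k)$ and the value of $f$ is $2\ii\im f$.

\begin{proof}[Proof of Theorem \ref{C}]
For (1), apply Theorem \ref{iso} with $\M_1=\M_2=\M\sqcup\overline\M$ and $g=1$ to the doubles of $\alpha$ and $\alpha'$. Its second conclusion gives the relation between the slopes, after we enlarge $S$ using the reflection $(p,q)\mapsto(-p,q)$. Its first conclusion gives $\im f(u(\alpha))=\im f(u(\alpha'))$. Since $\Theta=\im f-\frac\pi2\sum_k\ell_k$, the volumes agree.

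For (2), the hypothesis says that $\prod_kt_k=\prod_kt_k'$. Theorem \ref{iso} with $\M_1=\M_2=\M$ and $g=1$ gives $f(u(\alpha))=f(u(\alpha'))$. Now apply Theorem \ref{nzy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Equal complex volumes have equal real parts, and equal pseudo complex volumes give equal total core lengths. So it suffices to treat the volume and the total core length.

Regard the slopes on each cusp, together with $\infty$, as the one-point compactification of a discrete set. By compactness, it suffices to bound the multiplicities in a neighborhood of each $\beta$ in the closure of the set of geodesic fillings. If no entry of $\beta$ is $\infty$, then $\beta$ is isolated. Otherwise $\mathcal N=\M_\beta$ is the complement of a geodesic link in a hyperbolic manifold, so it is hyperbolic \cite{koj,sak}. The fillings near $\beta$ are the large fillings of $\mathcal N$. The bound for the volume then follows from Theorems \ref{nzy} and \ref{count}.

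For the total core length, let $\gamma$ be one of the cores added in forming $\mathcal N$. It is loxodromic in $\mathcal N$. Otherwise it would be trivial or peripheral, and in a geodesic filling near $\beta$ it would be homotopic to a multiple of another core, which is impossible. So the holonomy of $\gamma$, taken with modulus greater than $1$, is an even algebraic germ on the deformation space of $\mathcal N$. Let $g_0$ be the product of these germs over all such $\gamma$.

If a geodesic filling near $\beta$ has total core length $\ell$, then
\[
e^{2\ell}=|g_0(u)|^2\prod_k|t_k|^2,
\]
where $k$ runs over the cusps of $\mathcal N$. The factor $|g_0(u)|^2$ is the value, at the doubled filling, of the even algebraic germ $g_0g_0^*$ on the deformation space of $\mathcal N\sqcup\overline{\mathcal N}$. Apply Theorem \ref{iso} with $\M_1=\M_2=\mathcal N\sqcup\overline{\mathcal N}$, taking for $g$ the quotient of the two copies of this germ. If $\alpha,\alpha'$ are near $\beta$ and have the same total core length, then each varying slope of $\alpha'$ is one of at most $2n\,\#S$ slopes determined by $\alpha$. So there are at most $(2n\,\#S)^n$ such $\alpha'$.
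\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We use the theorem of J\o rgensen and Thurston in the following form \cite{thu}, \cite[Chapter E]{BePe}. Every sequence of hyperbolic $3$-manifolds of bounded volume has a subsequence $\M_{\alpha^{(i)}}$, where $\M$ is a fixed hyperbolic $3$-manifold and $\min_k|\alpha^{(i)}_k|\to\infty$. Entries $\infty$ are allowed, and so is a closed $\M$ with the empty filling.

Enumerate the hyperbolic $3$-manifolds as $\M^1,\M^2,\dots$. For each $j$, choose $R_j$ so large that Theorems \ref{nzy} and \ref{count} apply to the $R_j$-large fillings of $\M^j$, and let $c_j$ be the resulting bound. Put $c_j=1$ if $\M^j$ is closed.

There is $J$ such that every hyperbolic $3$-manifold of volume at most $V$ is an $R_j$-large filling of $\M^j$ for some $j\leq J$. Indeed, a sequence consisting of one exception for each $J$ would contradict the theorem just quoted. Hence $N(v)\leq c_1+\dots+c_J$ for all $v\leq V$.
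\end{proof}

\end{document}
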